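# A hidden conservation law and a band of conducting states for two-dimensional electrons in a random magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spinless electrons on the square lattice can conduct throughout their band in a short-range correlated random magnetic field with vanishing mean. The flux is half a quantum on one color of a checkerboard and is random, with a sign-symmetric law, on the other. At almost every energy, the Kubo–Greenwood conductivity, averaged over the logarithm of the level broadening, exceeds a universal positive multiple of $e^2/h$. For fields smoothed with a Gaussian kernel, of any strength and correlation length, this holds at every energy inside the band. The proof rests on a conserved operator, which supplies a winding number incompatible with localization. We also describe what survives when a weak random potential is added.

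## I. INTRODUCTION

Whether a random magnetic field (RMF) of zero mean must localize a two-dimensional electron gas is an old question, raised by gauge theories of doped Mott insulators and by the half-filled Landau level. Scaling theory [1] and the nonlinear $\sigma$ model [2] predict that it must. Zhang and Arovas proposed instead a line of critical points [3]. Nguyen later reported numerical evidence, in a lattice model with smoothly correlated flux, for a whole critical phase and for a hidden degree of freedom behind it [4].

The prevailing view today is that a generic RMF localizes all states, apart from the band center of a bipartite lattice [5]. Localization has been proved near spectral edges [6], and a recent preprint announces pure point spectrum at every disorder strength for the Anderson model without a field [7]. Proofs of delocalization in quantum Hall systems produce at least one delocalized energy between two different Chern numbers [8]. They do not apply to an ensemble symmetric under field reversal, whose Hall conductance vanishes. To our knowledge, no short-range, sign-symmetric RMF has been proved to support a band of conducting states of spinless electrons.

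*In this paper we prove that a large class of such fields does so, and we bound the conductivity from below by a universal constant.* Half of the fluxes in this class are pinned to $\pi$. The others may be weak or strong, correlated, and even discrete.

The choice of fields comes from the closest earlier work, that of Ho and Chalker [9]. They built a nearest-neighbor Hamiltonian from the unitary operator of the Chalker–Coddington network [10]. For independent uniform link phases they observed that all its eigenstates share one localization length, and they inferred its divergence at the symmetric point from the accepted behavior of the network. That behavior is supported by simulations and by an argument for a supersymmetric spin chain [11]. The rigorous results known to us concern cylinders, parameters far from the symmetric point, and interfaces [12]. The mapping is thus due to Ho and Chalker. Our contribution is the proof of conduction, including for correlated and nonuniform fluxes, where different energies are no longer statistically equivalent.

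The paper is organized as follows. Section II defines the model and states the result. Section III identifies the hidden degree of freedom. The next two sections study the sensitivity of the wavefunction to its surroundings and complete the proof. Section VI discusses the scope of the result, and an appendix treats the smoothed field of Ref. [4].

## II. CONDUCTING STATES IN A RANDOM MAGNETIC FIELD

We consider the one-particle Hamiltonian on $\ell^2(\mathbb Z^2)$

$$H=-\sum_{\langle ij\rangle}\left(e^{i\theta_{ij}}c_i^\dagger c_j+e^{-i\theta_{ij}}c_j^\dagger c_i\right).\tag{1}$$

A plaquette is labeled by its lower left corner $p$. Its flux $\phi_p$ is the phase of the product of hopping amplitudes taken counterclockwise. We call $p$ black if $p_1+p_2$ is even, and white otherwise. Distances between sets are taken in the maximum norm, and "the fluxes in a region" are those of plaquettes with all four corners in it.

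On white plaquettes we set $\phi_p=\pi$. The joint law of the black fluxes is subject to three conditions.

(a) It is invariant under translations that preserve the colors.

(b) It is invariant under $\phi\to-\phi$. Since $\pi\equiv-\pi$, the entire field is then symmetric under reversal.

(c) It is short-ranged: $\alpha(L)\le aL^{-12}$ for some $a$. Here $\alpha(L)$ is the supremum of $|\mathrm{Cov}(F,F')|$ over real functions, bounded by one, of the fluxes in two regions that are at least $L$ apart and lie in a common square of side $2000L$.

The main example is the field of Ref. [4], evaluated on the black plaquettes:

$$\phi_p=\kappa\sum_q f_q\,e^{-|p-q|^2/\sigma_f^2}.\tag{2}$$

The $f_q$ are independent and uniform in $[-1,1]$, and $\kappa,\sigma_f>0$ are arbitrary. Conditions (a) and (b) are evident, and (c) is checked in the Appendix.

For a random operator $B$, let

$$\|B\|_2^2=\frac14\sum_{x\in\{0,1\}^2}\mathbb E\,\big\|B|x\rangle\big\|^2 .$$

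We apply this norm to operators for which $\mathbb E|B_{yx}|^2$ is invariant under translations by $2\mathbb Z^2$. For these, $\|B^\dagger\|_2=\|B\|_2$. Hence multiplication on either side by a bounded operator of the same kind increases $\|\cdot\|_2$ by at most its uniform operator bound.

Let $X$ be the position operator and $G=(H-E-i\eta)^{-1}$. In units of $e^2/h$, the Kubo–Greenwood conductivity at broadening $\eta$, averaged over the two directions, is

$$\sigma(E,\eta)=\eta^2\|[X,G]\|_2^2=\frac{\eta^2}{4}\sum_{x\in\{0,1\}^2}\sum_y|y-x|^2\,\mathbb E|G_{yx}|^2.\tag{3}$$

In an Anderson insulator it tends to zero with $\eta$.

**Theorem.** *There is an absolute constant $\sigma_0>0$ such that, under (a)–(c),*

$$\liminf_{\varepsilon\to0}\frac1{\ln(1/\varepsilon)}\int_\varepsilon^1\min\{\sigma(E,\eta),1\}\,\frac{d\eta}{\eta}\ \ge\ \sigma_0\tag{4}$$

*for almost every $E$ with $|E|<2\sqrt2$. The bound holds for every such $E$ if the field is given by Eq. (2), or if the black fluxes are independent with a common symmetric density of bounded variation.*

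Before giving the proof we draw three consequences.

First, *the spectrum is almost surely $[-2\sqrt2,2\sqrt2]$.* It is nonrandom by ergodicity, and Sec. III shows that it lies in this interval. In a gap we would have $\sigma=O(\eta^2)$, contrary to Eq. (4).

Second, *there is no dynamical localization in any part of the band.* Let $f$ be a smooth function equal to one on an interval $I$ in the band. Consider the mean square displacement

$$M(T)=\frac2T\int_0^\infty e^{-2t/T}\,\|[X,e^{-itH}f(H)]\|_2^2\,dt .$$

Parseval's identity with $\eta=1/T$ gives $M(T)/T=\pi^{-1}\int\eta^2\|[X,Gf(H)]\|_2^2\,dE$. For $E$ inside $I$, the operator $G\,(1-f(H))$ is a smooth function of $H$ uniformly in $\eta$, so its commutator with $X$ stays bounded. The integrand is therefore at least $\sigma/2-O(\eta^2)$, and Fatou's lemma yields

$$\liminf_{T\to\infty}\frac1{\ln T}\int_1^T\frac{M(t)}{t}\,\frac{dt}{t}\ \ge\ \frac{\sigma_0|I|}{2\pi}.\tag{5}$$

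On logarithmic average, the spreading is at least diffusive.

Third, add independent site energies $w_i$ uniform in $[-W/2,W/2]$, with resolvent $G_W$ and conductivity $\sigma_W$. Since $[X,w]=0$, we have $[X,G]=(1+Gw)[X,G_W](1+wG)$. Thus

$$\sigma_W(E,\eta)\ge\sigma(E,\eta)/16\qquad\text{for }\eta\ge W/2.\tag{6}$$

Below, $C$ and $c$ denote positive absolute constants. A subscript $E$ allows dependence on the energy and on the law of the field.

## III. THE HIDDEN DEGREE OF FREEDOM

Orient even rows to the right and odd rows to the left. Orient even columns downward and odd columns upward. Each black plaquette becomes a directed cycle. For example, $o=(0,0)$ is counterclockwise and $o'=(1,1)$ is clockwise. Each white plaquette has two opposite corners $x,x'$ that are sources and two corners $y,y'$ that are sinks. Every site is a source of exactly one white plaquette and a sink of exactly one.

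Define $U_{yx}=H_{yx}/\sqrt2$ if $x\to y$ is an oriented bond, and $U_{yx}=0$ otherwise. On a white plaquette, the condition $\phi_p=\pi$ says precisely that

$$U_{yx}\overline{U_{yx'}}+U_{y'x}\overline{U_{y'x'}}=0 .$$

Each $2\times2$ block from sources to sinks is therefore unitary, and so is $U$. We obtain

$$H=\sqrt2\,(U+U^\dagger),\qquad J=-i\sqrt2\,(U-U^\dagger),\qquad [H,J]=0,\qquad H^2+J^2=8.\tag{7}$$

This is the correspondence of Ref. [9], read from the Hamiltonian to the network. The sign of the conserved operator $J$ is the hidden degree of freedom. It divides the states at $E=2\sqrt2\cos\vartheta$, $0<\vartheta<\pi$, into two sectors with $U=e^{\pm i\vartheta}$.

The translation $\tau=(1,1)$ reverses every arrow. Consequently the map

$$(\Theta\phi)_{p+\tau}=-\phi_p\tag{8}$$

sends $U$, up to gauge, to the translate of its transpose. By (a) and (b), $\Theta$ preserves the law of the field.

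To resolve one sector, put $z=e^{i\vartheta}$ and $V=\bar zU$. For a contraction $Y$ and $0\le r<1$, define

$$A_r(Y)=(1-rY)^{-1},\qquad S_r(Y)=(Y-r)A_r(Y).$$

The operator $S_r(Y)$ is a contraction, and it is unitary if $Y$ is. We omit the argument when $Y=V$. Physically, $S_r$ is the scattering matrix of the network with a weak lead attached to every site. Direct calculation gives

$$\begin{aligned}
S_r(Y)-S_r(Y')&=(1-r^2)A_r(Y)(Y-Y')A_r(Y'),\\
[B,S_r]&=(1-r^2)A_r[B,V]A_r,\\
1+rS_r&=(1-r^2)A_r,\\
1+S_r&=(1-r)(1+V)A_r,\\
S_\rho(S_r(Y))&=S_{(r+\rho)/(1+r\rho)}(Y).
\end{aligned}\tag{9}$$

We call $E$ *regular* if

$$(1-r^2)\|A_r\|_2^2\le C_E\qquad\text{for all }r.\tag{10}$$

The left side is the Poisson integral at $rz$ of the density-of-states measure of $U$. By Fatou's theorem on radial limits, almost every energy is regular. The Appendix shows that every energy inside the band is regular for the two families named in the theorem.

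The conductivity of one sector is measured by $g_r=\|[X,S_r]\|_2^2$. At a regular energy it is related to $\sigma$ by

$$\sqrt{g_r}\le86\sqrt{\sigma(E,\eta)}+C_E\sqrt{1-r}\qquad\text{if}\quad1\le\frac{\eta}{(1-r)\sin\vartheta}\le2.\tag{11}$$

To see this, write $A=A_r$ and $\dot U=[X,U]$, so that $[X,H]=\sqrt2(\dot U-U^\dagger\dot UU^\dagger)$. For $|u|=1$ we have $|u-z|\le2|1-r\bar zu|$, whence $\|AU^\dagger-\bar zA\|\le2$. Since $|1-\bar z^2|=2\sin\vartheta$ and $\|A\|_2\ge1/2$,

$$2\sqrt2\sin\vartheta\,\|A\dot UA\|_2\le\|A[X,H]A\|_2+C\|A\|_2 .$$

Split $A=A_{\rm near}+A_{\rm far}$ according to whether the spectral value $u$ of $U$ satisfies $|u-z|\le\sin\vartheta$. Then $\|A_{\rm far}\|\le2/\sin\vartheta$. In the near part,

$$|\sqrt2(u+\bar u)-E-i\eta|\le\sqrt2\,|u-z||u-\bar z|+\eta\le11\sin\vartheta\,|1-r\bar zu| .$$

Thus $A_{\rm near}$ equals $G$ times a function of $U$ bounded by $11\sin\vartheta$. Using $[X,G]=-G[X,H]G$, we find

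$$\|A[X,H]A\|_2\le121\sin^2\vartheta\,\|[X,G]\|_2+C_E\|A\|_2 .$$

Together with $\sqrt{g_r}\le2(1-r)\|A\dot UA\|_2$ and Eq. (10), this proves Eq. (11).

## IV. SENSITIVITY OF THE WAVEFUNCTION TO ITS SURROUNDINGS: A TOPOLOGICAL BOUND

In the spirit of Edwards and Thouless [13], we measure the response of a sample to its boundary conditions. Let $Q$ be a square of $L\times L$ sites and $Q^*$ the concentric square of side $3L$. Write $\chi_\Lambda$ for the projection onto a region $\Lambda$. A contraction $Y$ on $\ell^2(\mathbb Z^2)$ is *admissible for $Q$* if $\chi_{Q^*}Y\chi_{Q^*}=\chi_{Q^*}V\chi_{Q^*}$. Define

$$e_r(Q)=\sup_{Y,Y'}\max\Big\{\big\|[S_r(Y)-S_r(Y')]\chi_Q\big\|,\ \big\|\chi_Q[S_r(Y)-S_r(Y')]\big\|\Big\},$$

where $Y,Y'$ are admissible. Let $\delta_r(L)$ be the largest value of $\mathbb E\,e_r(Q)$ among squares of side $L$.

The variable $e_r(Q)\le2$ is gauge invariant and depends only on the fluxes in $Q^*$. It is measurable: $V$ is a fixed unitary multiplied on both sides by diagonal phases, so $e_r(Q)$ is a supremum of continuous functions of finitely many phases.

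One admissible choice is the open sample, for which we write $S^Q=S_r(\chi_{Q^*}V\chi_{Q^*})$. This operator commutes with $\chi_{Q^*}$. Hence every admissible $Y$ obeys

$$\|(1-\chi_{Q^*})S_r(Y)\chi_Q\|\le e_r(Q),\qquad\|\chi_QS_r(Y)(1-\chi_{Q^*})\|\le e_r(Q).\tag{12}$$

We shall prove that *for all $\vartheta$ and $r$, and all $L\ge3$ with $\alpha(L)\le1/4$,*

$$\frac{\delta_r(L)}{(1-r)^2}+L\,\|S_r+1\|_2\ \ge\ c.\tag{13}$$

The argument uses Laughlin's flux insertion in its scattering form [14]. The principle that a symmetry of the ensemble can obstruct localization is familiar from random Dirac fermions and statistical topological insulators [15]. We drop the subscript $r$ during the proof.

*A local winding number.* Let $\mathcal A$ and $D$ be finite regions, and let $p$ be a black plaquette outside $\mathcal A$. Consider all configurations $\phi'$ of black fluxes that agree with $\phi$ in $\mathcal A$, and mark their operators with a prime. The determinant of $\chi_DS'\chi_D$ on $\ell^2(D)$ is gauge invariant. It is continuous in $\phi'$ for the product topology, because the power series of $S'$ converges uniformly.

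If this determinant never vanishes, let $N(\mathcal A,D,p)$ be its winding number as $\phi'_p$ increases by $2\pi$. The configurations $\phi'$ form a connected product of circles, so the winding number does not depend on the other free fluxes. Thus $N$, and the event that it is defined, depend only on the fluxes in $\mathcal A$.

Tile the lattice by $L\times L$ squares, with $o$ and $o'$ inside the central tile. Number the successive rings of tiles around it by $1,2,\ldots$. Let $\mathcal A_1$ consist of rings 2–9 and $\mathcal A_2$ of rings 11–18. Let $D_1$ and $D_2$ be the full squares ending with rings 5 and 14. Set

$$n_1=N(\mathcal A_1,D_1,o),\qquad n_1'=N(\mathcal A_1+\tau,D_1+\tau,o'),\qquad n_2=N(\mathcal A_2,D_2,o).$$

With $\beta=1/100$, let $\mathcal G$ be the event

$$\sum_{Q\text{ in rings 2–18}}\left[\frac{e(Q)}{(1-r)^2}+\|(S+1)\chi_Q\|\right]\le\beta .\tag{14}$$

We show that on $\mathcal G$ the three integers are defined and satisfy

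$$n_1=n_2=n_1'+1.\tag{15}$$

*The integers are defined.* If $\phi'$ agrees with $\phi$ in $Q^*$, a gauge transform of $V'$ is admissible for $Q$. Therefore $\|(S'+1)\chi_Q\|\le\|(S+1)\chi_Q\|+e(Q)$, and Eq. (12) holds for $S'$. These norms are gauge invariant, so the gauge may be chosen separately for each tile. For any union $\Lambda$ of such tiles from rings 2–18,

$$\|\chi_\Lambda(S'+1)\|=\|(S'+1)\chi_\Lambda\|\le\beta,\tag{16}$$

where the equality follows from unitarity.

Take any of the three pairs $(\mathcal A,D)$, with $j=5$ or $14$ as appropriate. All bonds leaving $D$ lie in the union $Z$ of rings $j$ and $j+1$. Let $Z^+$ be the union of rings $j-1,\ldots,j+2$. Every tile $Q$ of $Z^+$ has $Q^*\subset\mathcal A$. Equations (9), (12) and (14) give

$$\|(1-\chi_{Z^+})A'\chi_Z\|\le\beta(1-r),\qquad\|\chi_ZA'(1-\chi_{Z^+})\|\le\beta(1-r).\tag{17}$$

Now $[\chi_D,S']=(1-r^2)A'\chi_Z[\chi_D,V']A'$ and $\|A'\|\le(1-r)^{-1}$. By Eq. (17), the rows of this commutator outside $Z^+$ contribute at most $2\beta$ to its norm. By Eq. (16), so do the rows inside $Z^+$. Hence $\|[\chi_D,S']\|\le4\beta$. All singular values of $\chi_DS'\chi_D$ on $\ell^2(D)$ are then at least $1-4\beta$, and the determinant cannot vanish.

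*The choice of square does not matter.* Vary only the fluxes at $o$ and $o'$, and let $D$ be $D_1$ or $D_1+\tau$. By Eq. (16), the restriction of $S'$ to $D_2$ differs by at most $2\beta$ from $(\chi_DS'\chi_D)\oplus(-1)$. The straight line between these matrices consists of invertible matrices. Their determinants therefore have the same winding numbers.

*The windings at $o$ and $o'$ differ by one.* Let $x=(1,1)$ and $V_\gamma=e^{i\gamma|x\rangle\langle x|}V$. This changes the flux at $o$ by $\gamma$ and the flux at $o'$ by $-\gamma$, and changes no other flux. By Eq. (9), the range of $S(V_\gamma)-S$ lies along the unit vector $v\propto A|x\rangle$. Unitarity then forces

$$S(V_\gamma)=\big[1+(\mu(\gamma)-1)|v\rangle\langle v|\big]S,\qquad|\mu(\gamma)|=1 .$$

The phase $\mu$ is continuous in $(r,\gamma)$ and equals $e^{i\gamma}$ at $r=0$. It therefore winds once.

Take $D=D_2$. We have

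$$(1-\chi_D)A|x\rangle=-r(1-\chi_D)A[\chi_D,V]\chi_ZA|x\rangle ,$$

whose norm is at most $\beta$ by Eq. (17). Since $\|A|x\rangle\|\ge1/2$, it follows that $\|(1-\chi_D)v\|\le2\beta$. Replacing $v$ by the normalized vector $\chi_Dv$ changes $S(V_\gamma)$ by at most $4\beta$, which does not affect the winding of the restricted determinant. After the replacement, that determinant is $\mu(\gamma)\det(\chi_DS\chi_D)$. Thus $N(\mathcal A_2,D_2,o)-N(\mathcal A_2,D_2,o')=1$, and Eq. (15) follows.

*The symmetry makes $\mathcal G$ fail with positive probability.* Let $s_1,s_2,s_1'$ be the signs of $n_1-\frac12$, $n_2-\frac12$, $n_1'+\frac12$, each set to zero where its integer is undefined. On $\mathcal G$ they coincide and equal $\pm1$. Transposition preserves determinants, while $\Theta$ reverses the inserted flux. Hence $n_1'(\Theta\phi)=-n_1(\phi)$, and $\mathbb Es_1'=-\mathbb Es_1$.

Writing $P$ for the probability that $\mathcal G$ fails, we obtain $|\mathbb Es_1|\le P$ and $\mathbb Es_1s_2\ge1-2P$. But $s_1$ and $s_2$ depend on regions at least $L$ apart, so

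$$\tfrac14\ge\alpha(L)\ge\mathrm{Cov}(s_1,s_2)\ge1-3P .$$

Thus $P\ge1/4$. The Hilbert–Schmidt norm gives $\mathbb E\|(S+1)\chi_Q\|\le2L\|S+1\|_2$. Markov's inequality applied to Eq. (14) now proves Eq. (13).

At a regular energy, Eqs. (9) and (10) give $\|S_r+1\|_2\le C_E\sqrt{1-r}$. Choose $L=\lfloor c_E(1-r)^{-1/2}\rfloor$, with $c_E$ so small that the second term of Eq. (13) is at most $c/2$. For $r$ close to one, we conclude that

$$\sup_LL^{12}\delta_r(L)\ \ge\ c_E\,(1-r)^{-4}.\tag{18}$$

## V. SENSITIVITY OF THE WAVEFUNCTION TO ITS SURROUNDINGS: SCALING

We next show that the sensitivity cannot grow as fast as Eq. (18) requires unless the system conducts. That slow transport can start a multiscale analysis is an idea of Germinet and Klein [16]. Here we iterate in the broadening, reducing it by a fixed factor at each step. The resolvents in a single step are then bounded deterministically, so the iteration needs no Wegner estimate.

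Fix $K\ge8$, to be chosen below, and put $r_k=(K^k-1)/(K^k+1)$ and $\rho=r_1$. We abbreviate the subscript $r_k$ to $k$. By Eq. (9), $S_{k+1}(Y)=S_\rho(S_k(Y))$. Define

$$m_k=\max\Big\{1,\ a,\ \sup_LL^{12}\delta_k(L)\Big\}.$$

An admissible contraction has the same rows and columns as $V$ at the sites of $Q$, because their parts inside $Q^*$ already have norm one. Hence $\delta_0=0$ and $m_0<\infty$. We claim that

$$m_{k+1}\le C_0\Big[K^2+K^{25}\min\{1,K\sqrt{g_k}\}\Big]m_k,\tag{19}$$

with an absolute constant $C_0$, independent of $K$.

*Local approximation.* Let $Q$ have side $L$. Since $\delta\le2$, we may assume $L\ge300$. Put $\ell=\lfloor L/300\rfloor$ and tile the lattice by squares $q$ of side $\ell$. Let $d(x)$ be the distance from $x$ to $Q$, and let $\Lambda=\{d\le251\ell\}$. Denote by $\Lambda'$ the union of the tiles within distance $2\ell$ of $\Lambda$. There are at most $C$ such tiles, and each has $q^*\subset Q^*$. With the open-sample operators $S^q$ taken at $r_k$, define

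$$\hat S=\sum_qS^q\chi_q,\qquad\mathcal E=\sum_{q\subset\Lambda'}e_k(q).$$

Let $Y,Y'$ be admissible for $Q$, and write $S=S_k(Y)$ and $S'=S_k(Y')$. Then

$$\|(S-S')\chi_\Lambda\|\le\mathcal E,\qquad\|(S'-\hat S)\chi_{\Lambda'}\|\le\mathcal E,\qquad\|\chi_\Lambda(S'-\hat S)\|\le2\mathcal E.\tag{20}$$

The first two bounds follow by summing over tiles. For the third, split the columns into $\Lambda'$ and its complement. On the complement $\chi_\Lambda\hat S$ vanishes, and $\chi_\Lambda S'$ is controlled by Eq. (12).

For $j=1,\ldots,25$, let $F_j$ equal one for $d\le10j\ell$, vanish for $d\ge(10j+1)\ell$, and be linear in $d$ in between. Set

$$b_j=\sum_q\|[F_j,S^q]\chi_q\| .$$

A term is nonzero only if $F_j$ varies on $q^*$. This places $q^*$ in the annulus

$$\mathcal B_j=\{(10j-3)\ell<d<(10j+4)\ell\}.$$

Each term is gauge invariant, so $b_j$ depends only on the fluxes in $\mathcal B_j$. The commutator $[F_j,\hat S]$ has norm at most $b_j$, and its rows and columns are supported in $\mathcal B_j$. By Eq. (20), it differs from $[F_j,S']$ by at most $3\mathcal E$.

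*Decay through the annuli.* Let $u$ be a unit vector supported in $Q$, and let $\psi=(1-\rho S')^{-1}u$. The inverse has norm at most $K$. Since $(1-F_j)u=0$,

$$(1-\rho S')(1-F_j)\psi=-\rho[F_j,S']\psi .$$

Put $y_0=\|\psi\|\le K$ and $y_j=\|(1-F_j)\psi\|$. Then $y_j\le y_{j-1}$ and $\|\chi_{\mathcal B_j}\psi\|\le y_{j-1}$. It follows that

$$y_j\le\min\{1,Kb_j\}\,y_{j-1}+3K^2\mathcal E .$$

The first identity in Eq. (9), applied with parameter $\rho$, gives

$$\|[S_\rho(S)-S_\rho(S')]u\|\le2\|(S-S')\psi\|\le2K\mathcal E+4y_{25}.$$

The same argument applies to the adjoints, since $e_k$ controls rows as well as columns. Therefore

$$e_{k+1}(Q)\le CK^2\mathcal E+4K\prod_{j=1}^{25}\min\{1,Kb_j\}.\tag{21}$$

*The average of one factor.* We need two bounds:

$$\mathbb Eb_j\le C\big[\sqrt{g_k}+\delta_k(\ell)\big],\qquad\mathbb Eb_j\le C(\lambda/\ell)^{1/2},\qquad\lambda=m_k^{1/12}.\tag{22}$$

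Each of the at most $C$ terms of $b_j$ is bounded by $\|[F_j,S_k]\chi_q\|+2e_k(q)$, where $S_k$ belongs to the infinite system. As $F_j$ has slope at most $1/\ell$,

$$\mathbb E\|[F_j,S_k]\chi_q\|^2\le\ell^{-2}\sum_{x\in q}\sum_y|y-x|^2\,\mathbb E|(S_k)_{yx}|^2\le4g_k .$$

The area of $q$ cancels the factor $\ell^{-2}$, which is special to two dimensions. This proves the first bound.

The second is trivial if $\ell<\lambda$. Otherwise, use finer tiles $t$ of side $s=\lceil\sqrt{\lambda\ell}\,\rceil$. Each $[F_j,S^t]\chi_t$ has norm at most $Cs/\ell$. The tiles fall into nine families within which the squares $t^*$ are disjoint, so the sum of these operators also has norm at most $Cs/\ell$. Replacing $S_k$ by $\sum_tS^t\chi_t$ on the columns in $q$ costs at most $C(\ell/s)^2\delta_k(s)$ on average. Since $\delta_k(s)\le(\lambda/s)^{12}$ and $\delta_k(\ell)\le(\lambda/\ell)^{12}$, the second bound follows.

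*The recursion.* The annuli $\mathcal B_j$ are at least $\ell$ apart and lie in $Q^*$, whose side is at most $1800\ell$. By (c), the average of the product in Eq. (21) exceeds the product of the averages by at most $24\alpha(\ell)$. Apply the second bound of Eq. (22) to 24 factors and the first bound to the remaining one, remembering that all factors are at most one. The result is

$$\delta_{k+1}(L)\le C\Big[K^2\delta_k(\ell)+K\alpha(\ell)+K^{25}\min\{1,K\sqrt{g_k}\}\,m_k\,\ell^{-12}\Big].$$

Multiplication by $L^{12}\le(600\ell)^{12}$ proves Eq. (19).

We can now finish the proof of the theorem. Choose $K=\max\{8,2C_0\}$, and call step $k$ *conducting* if $g_k>K^{-48}$. By Eq. (19), a conducting step multiplies $m_k$ by at most $K^{26}$, and any other step by at most $K^3$. Let $\nu_k$ count the conducting steps before step $k$. At a regular energy, Eq. (18) gives, for large $k$,

$$c_EK^{4k}\le m_k\le m_0K^{3k+23\nu_k},\qquad\text{so}\qquad\nu_k\ge\frac k{23}-C_E .$$

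For every sufficiently late conducting step, Eq. (11) shows that $\sigma(E,\eta)\ge\sigma_*\equiv K^{-48}/172^2$ throughout the interval $(1-r_k)\sin\vartheta\le\eta\le2(1-r_k)\sin\vartheta$. These intervals are disjoint, and each has logarithmic length $\ln2$. Equation (4) follows with

$$\sigma_0=\frac{\sigma_*\ln2}{23\ln K}.$$

## VI. DISCUSSION

The theorem shows that spinlessness, short-range correlations and symmetry under field reversal do not suffice to localize electrons in a RMF. It does not contradict the $\sigma$-model prediction for generic fields [2], which assumes that there is no further conserved quantity. In our ensemble, $J$ separates two networks. Localization in either would select an integer $n$, whereas the symmetry (8) requires $n=1-n$.

Two comments delimit the result.

(i) Reference [4] claimed a critical phase for unconstrained fluxes, persisting up to a site disorder $W_c\approx4$. We do not establish that claim. A site potential, or a fluctuation of the white fluxes, destroys the conservation of $J$, and we expect localization at sufficiently large scales. What remains proved for $W>0$ is Eq. (6): the lower bounds on the conductivity persist, up to a constant factor, down to a broadening of order $W$. The conserved sign of $J$ is also a different object from the vortex fugacity proposed in Refs. [3,4].

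(ii) Each sector is a self-dual network, so its states should belong to the quantum Hall critical point. We have proved only the lower bound expected of such states, with a constant far from optimal and on logarithmic average. An upper bound, the existence of the limit $\eta\to0$, and the spectral type are not determined here.

In conclusion, a whole band of conducting states protected by a hidden degree of freedom exists for spinless electrons in a short-range RMF with vanishing mean. It occurs for every law satisfying (a)–(c), and the bound on its conductivity does not depend on the energy, the strength of the field, or its correlation length.

## APPENDIX: THE SMOOTHED RANDOM FIELD

Write Eq. (2) as $\phi=\mathsf Kf$, for the moment on all plaquettes. By Poisson summation, the Fourier transform of the Gaussian kernel is smooth and strictly positive. Thus $\mathsf K\ge k_0>0$, and $\mathsf K^{-1}$ has a summable kernel. Constants in this appendix may depend on the law of the field.

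We first check (c). Let $\Lambda$ be the union of the two sets of plaquettes, so that $|\Lambda|\le CL^2$. Truncating the kernel at distance $L/3$ gives a field $\tilde\phi$ whose restrictions to the two sets are independent.

Condition on the $f_q$ outside $\Lambda$. Then $\phi_\Lambda=\mathsf K_\Lambda f_\Lambda+h$ for a fixed vector $h$, and the principal submatrix $\mathsf K_\Lambda$ is at least $k_0$. We may therefore write $\tilde\phi_\Lambda=\mathsf K_\Lambda f'+h$, where $f_\Lambda\mapsto f'$ is an affine map whose coefficients differ from those of the identity by $O(e^{-cL^2})$. For large $L$, the vector $f'$ is uniform on a parallelepiped lying between the cubes of half-side $1-\epsilon$ and $1+\epsilon$, with $\epsilon=O(e^{-cL^2})$. Its law is within $C|\Lambda|\epsilon$ of that of $f_\Lambda$ in total variation. Hence $\alpha(L)=O(e^{-cL^2})$.

We next check Eq. (10) at every energy. For any site $x$, the replacement $V\to V_\gamma=e^{i\gamma|x\rangle\langle x|}V$ shifts the two adjacent black fluxes by $\pm\gamma$. This is a shift of $f$ by a vector of $\ell^1$ norm at most $C|\gamma|$. It changes the law of the field by at most $C|\gamma|$ in total variation. The same holds directly for independent fluxes with a density of bounded variation.

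Consider the gauge-invariant quantity

$$R(\gamma)=(1-r^2)\big\|A_r(V_\gamma)|x\rangle\big\|^2=\mathrm{Re}\,\langle x|(1+rV_\gamma)(1-rV_\gamma)^{-1}|x\rangle\ge0 .$$

The matrix element is holomorphic in $\zeta=e^{i\gamma}$ on the closed unit disk. At $\zeta=0$ it equals one, because row $x$ of $V_\gamma$ then vanishes. The average of $R$ over $\gamma$ is therefore one. It follows that

$$\Phi(t)=\frac1{2\pi}\int_0^{2\pi}\gamma\,R(\gamma+t)\,d\gamma$$

lies in $[0,2\pi]$, and integration by parts gives $\Phi'(0)=R(0)-1$. Now $\Phi(t)$ is $\Phi(0)$ evaluated in the field shifted by $t$, so $|\mathbb E\Phi(t)-\mathbb E\Phi(0)|\le C|t|$. Hence $\mathbb ER(0)\le1+C$, uniformly in $r$, $\vartheta$ and $x$. This is Eq. (10).
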